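\documentclass[11pt]{amsart}
\usepackage[left=1.25in,right=1.25in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\Tmf}{\mathrm{Tmf}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\sus}{\mathrm{ss}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
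\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CT}{CT}

\title{Unique and exotic multiplications on topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We settle the uniqueness problem for the $\Einf$ structure on topological
  modular forms. The ring spectra $\tmf$, $\Tmf$ and $\TMF$ each have exactly one
  $\Einf$ refinement up to equivalence, with no prime inverted or completed. In
  contrast, the underlying spectrum of $\tmf$ carries a continuum of
  inequivalent $\Einf$ structures, all with the same homotopy ring, the same
  completions and the same rationalization. The second result rests on a
  construction of stable operations from Hecke operators and their Anderson
  duals.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cohomology theory can be multiplicative in more than one sense. Cup products
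make its representing spectrum a commutative ring up to homotopy, while power
operations and a symmetric monoidal category of modules call for the much larger
collection of data known as an $\Einf$ structure. Such structures are often
built by obstruction theory, and the construction involves choices. Whenever one
is found, it is therefore important to know how much of it was forced.

The answer is known for several of the basic theories.
\begin{enumerate}
\item Baker and Richter proved that the ring spectra $KU$ and $KO$, and their
  connective covers, have unique $\Einf$ structures \cite{BR1,BR2}.
\item The same holds for Morava $E$-theory, by the theorem of Goerss, Hopkins
  and Miller \cite{GH1}.
\item Uniqueness fails for periodic complex bordism, by work of Hahn and Yuan
  \cite{HY}, and for $L_{K(1)}E_2$, by work of VanKoughnett \cite{VK}.
\end{enumerate}

The height two counterpart of real $K$-theory is the theory of
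\textbf{topological modular forms}. It has a connective version $\tmf$, a
periodic version $\TMF$, and an intermediate version $\Tmf$. All three are
obtained from the sections of a sheaf of $\Einf$ rings on the compactified
moduli stack of elliptic curves. Davies proved that this sheaf is unique up to
homotopy \cite{Dav1}. An $\Einf$ structure on the spectrum $\tmf$ does not come
with a sheaf, however, and to our knowledge the uniqueness problem for $\tmf$
itself has remained open.

The problem has two forms, according to whether one fixes the multiplication up
to homotopy or only the spectrum. We solve both, and the answers are opposite.

\begin{thm}[Theorem \ref{uniqueness}]\label{intro unique}
  Let $X$ be $\tmf$, $\Tmf$ or $\TMF$. An $\Einf$ ring which is equivalent to $X$
  as a homotopy commutative ring spectrum is equivalent to $X$ as an $\Einf$
  ring.
\end{thm}

\begin{thm}[Theorem \ref{exotic}]\label{intro exotic}
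  There are $2^{\aleph_0}$ $\Einf$ rings with underlying spectrum $\tmf$, no two
  of which are equivalent even as homotopy commutative ring spectra. They can be
  chosen so that their homotopy rings are isomorphic to $\pi_*\tmf$, and so that
  their rationalizations and all their $p$-completions are $\Einf$ equivalent to
  those of $\tmf$.
\end{thm}

The rings in Theorem \ref{intro exotic} are easy to describe. We take the
arithmetic square of $\tmf$ and rescale $c_4$ and $c_6$ by $13$-adic units before
gluing. The work lies in proving that this does not change the spectrum. That
requires many additive operations at every prime, and we show that, in any
finite range of weights, there are as many as there could be up to finite index.
Write $M_k = \pi_{2k}\tmf \otimes \Q$ for the space of modular forms of weight
$k$.

\begin{thm}[Theorem \ref{operations}]\label{intro operations}
  For every prime $\ell$ and every $N$, the self-maps of $\tmf^\wedge_\ell$ span
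  the $\Q_\ell$-vector space $\prod_{k \le N}\End(M_k \otimes \Q_\ell)$.
\end{thm}

\subsection{Related work and methods}

The proof of Theorem \ref{intro unique} follows the chromatic plan by which
$\tmf$ is constructed in \cite{Beh}, and which is also used in \cite{Dav1}. At
height two, the $\Einf$ structure is rigid. At height one, it involves a lift of
Frobenius which the $K(1)$-local ring spectrum does not record, and we recover
this lift from the overlap of the two heights. The prime $2$ needs a further
argument, because there the gluing map is not determined by its effect on
$K$-theory. We use the cell structure of Hopkins and Laures \cite{Hop,Lau2} to
show that the ambiguity can be absorbed on the height one side.

Theorem \ref{intro exotic} is analogous to Rector's construction of uncountably
many loop structures on $S^3$ \cite{Rec}. Regluing an arithmetic square is a
classical technique \cite{Wil}, and the idea that the result is controlled by
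determinants goes back to Zabrodsky \cite{Zab}. For finite complexes, the
self-maps needed for such arguments exist for formal reasons. For $\tmf$ they
must be constructed.

Stable Hecke operators on periodic elliptic cohomology are due to Baker
\cite{Bak}, and on $\TMF$ to Davies \cite{Dav2}. These commute, so they cannot
suffice for Theorem \ref{intro operations}. We use in addition the operators
$f \mapsto \Delta^{-1}T_n(\Delta f)$, which are the Serre duals of Hecke
operators in negative weight. To realize both families, we pass from
cooperations to operations, as Adams and Clarke did for $K$-theory \cite{AC}. The
inputs are the self-duality of $\Tmf$ \cite{Sto,BRo} and the two-variable
$q$-expansions of Laures \cite{Lau1}.

\subsection{Outline of the paper}

Sections 2 and 3 collect what we need about topological modular forms and about
$K(1)$-local $\Einf$ rings. Section 4 proves the uniqueness theorem. Section 5
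constructs stable operations and does not depend on sections 3 and 4. In section
6 we define the exotic rings, identify their underlying spectra, and tell them
apart.

\subsection{Notation}

A \textbf{ring spectrum} is a commutative monoid in the stable homotopy category,
and a \textbf{ring map} is a map of such monoids. The symbol $\Map$ always
denotes a space of $\Einf$ maps.

When a prime $p$ is fixed, we put
\[ Y^\ord = L_{K(1)}Y, \qquad Y^\sus = L_{K(2)}Y, \qquad
   Y^\tr = L_{K(1)}L_{K(2)}Y. \]
We write $K^\vee_*Y = \pi_*L_{K(1)}(KU \wedge Y)$, and define $KO^\vee_*Y$ in the
same way.

The ring of rational modular forms is $M = \bigoplus_k M_k = \Q[c_4,c_6]$. The
discriminant is $\Delta$, and $j = c_4^3/\Delta$. The Eisenstein series of weight
$k$ with constant term $1$ is $E_k$. The constant term of a Laurent series
$\phi$ in $q$ is $\CT(\phi)$, and $\A$ is the ring of finite ad\`eles of $\Q$.

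\section{Background on topological modular forms}

\subsection{Global properties}

The following results are known. For (a), see \cite{Beh,BRo}; for (b),
\cite{Mat}; and for (c), \cite[Appendix A]{HL}. Part (d) is proved in \cite{Sto}
for odd $\ell$ and in \cite[Chapter 10]{BRo} for $\ell = 2$.

\begin{thm}\label{global facts}
  \hfill
  \begin{enumerate}[(a)]
  \item The homotopy groups of $\Tmf$ are finitely generated, $\tmf$ is its
    connective cover, and $\pi_*\tmf[1/6] = \Z[1/6][c_4,c_6]$. The forms $c_4$
    and $\Delta^{24}$ lift to $\pi_*\tmf$, and
    \[ \TMF \simeq \tmf[\Delta^{-24}], \qquad
       \Tmf \simeq \tmf[c_4^{-1}] \times_{\tmf[(c_4\Delta^{24})^{-1}]}
       \tmf[\Delta^{-24}]. \]
  \item The ring $MU_*\tmf$ is torsion-free and concentrated in even degrees.
    There are finite complexes $F_2$ and $F_3$, with even cells and bottom cell in
    dimension zero, and equivalences of $\tmf$-modules
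    \[ \tmf_{(2)} \wedge F_2 \simeq \tmf_1(3)_{(2)}, \qquad
       \tmf_{(3)} \wedge F_3 \simeq \tmf_1(2)_{(3)}. \]
  \item There is a ring map $\tmf \to KU[[q]]$ which induces $q$-expansion.
  \item For each prime $\ell$ there is an equivalence of $\tmf$-modules
    $\Tmf^\wedge_\ell \simeq \Sigma^{-21}I_{\Z_\ell}\Tmf$, where $I_{\Z_\ell}$ is
    the Anderson dual with coefficients in $\Z_\ell$.
  \end{enumerate}
\end{thm}

The ring spectra $\tmf_1(3)_{(2)}$, $\tmf_1(2)_{(3)}$, and $\tmf_{(\ell)}$ for
$\ell \ge 5$ are complex orientable. In each of them, the prime, $v_1$ and $v_2$
form a regular sequence with finite quotient. Hence each becomes Landweber exact
when $c_4$ or $\Delta^{24}$ is inverted. Note also that, by (b) and the nilpotence
theorem \cite{DHS}, every torsion element of $\pi_*\TMF$ is nilpotent.

\subsection{Chromatic localizations}

Fix a prime $p$, and let $X$ be $\tmf$ or $\TMF$. The spectra $\Tmf_{(p)}$ and
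$\TMF_{(p)}$ are $E(2)$-local. The cofiber of $\tmf \to \Tmf$ is bounded above, so
it is $K(1)$-acyclic and $K(2)$-acyclic. Therefore the map
\begin{equation}\label{fracture}
  X^\wedge_p \longrightarrow X^\ord \times_{X^\tr} X^\sus
\end{equation}
is an equivalence on connective covers. Moreover $\tmf^\sus \simeq \TMF^\sus$.

The ring $V = K^\vee_0\tmf$ is Katz's ring of generalized $p$-adic modular
functions, and $K^\vee_1\tmf = 0$ \cite{Beh}. It classifies ordinary or nodal
curves with a trivialization of the formal group. It is $p$-complete and
torsion-free, and $\Spec V/p$ is the Igusa tower, a pro-\'etale
$(1+2p\Z_p)$-torsor over a smooth affine curve. The ring $K^\vee_0\TMF$ is the
completion of $V[\Delta^{-1}]$. By the $q$-expansion principle, the kernel of
$\pi_*X^\wedge_p \to K^\vee_*X$ is the torsion subgroup.

Choose $N \ge 3$ prime to $p$, and put $R = \TMF(N)^\sus$. By the Serre--Tate
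theorem, $R$ is a finite product of height two Morava $E$-theories with finite
residue fields. Let $\m$ be the Jacobson radical of $R_0$, and write
$R^\vee_*Y = \pi_*L_{K(2)}(R \wedge Y)$.

\begin{proposition}\label{local facts}
  \hfill
  \begin{enumerate}[(a)]
  \item $R^\vee_*\tmf$ is even and pro-free over each factor of $R_*$, and
    $R^\vee_0\tmf/\m$ is a filtered colimit of finite \'etale $R_0/\m$-algebras.
  \item $K^\vee_*X^\tr$ is even and torsion-free, and both of the maps
    \[ K^\vee_0X \longrightarrow K^\vee_0X^\tr \longrightarrow K^\vee_0R \]
    are injective.
  \end{enumerate}
\end{proposition}

\begin{proof}
  The map $\TMF[1/N] \to \TMF(N)$ is a faithful Galois extension with group
  $G = GL_2(\Z/N)$ \cite{MM}. So $R^\vee_*\tmf$ and $K^\vee_*X^\tr$ are computed by
  the homotopy fixed point spectral sequences for the action of $G$ on
  $R^\vee_*R$, through the second factor, and on $K^\vee_*R$.

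  By Landweber exactness these two rings are even, the first is pro-free, and the
  second is torsion-free. The quotient $R^\vee_0R/\m$ classifies isomorphisms
  between formal groups of height two over finite fields, so it is a colimit of
  finite \'etale algebras. The automorphisms of an elliptic curve act faithfully
  on its formal group. Thus $G$ acts freely on $\Spec R^\vee_0R/\m$ and on
  $\Spec K^\vee_0R/p$. Both spectral sequences therefore collapse to the
  invariants, over which the two rings are $G$-Galois. This proves everything
  except the injectivity of the first map in (b).

  For that, consider the map from $\Spec (R_0/p)[v_1^{-1}]$ to the ordinary locus
  in characteristic $p$. Its target is reduced and irreducible, and its image
  contains the generic point, so it is schematically dominant. This property
  survives flat base change to the Igusa tower. Hence $K^\vee_0X \to K^\vee_0R$ is
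  injective modulo $p$. The source is complete and the target is torsion-free, so
  the map is injective.
\end{proof}

At the prime $2$ we will need a few homotopy groups.

\begin{proposition}\label{homotopy at 2}
  Let $p = 2$. Then $\pi_0X^\ord = (K^\vee_0X)^{\Z_2^\times}$ is the $2$-completion
  of $\Z[j^{-1}]$ if $X = \tmf$, and of $\Z[j^{\pm1}]$ if $X = \TMF$. The ring
  $\pi_0X^\tr$ is $\Z_2((j))^\wedge_2$. For both $X^\ord$ and $X^\tr$, the groups
  $\pi_1$ and $\pi_2$ are free of rank one over $\pi_0/2$, on $\eta$ and $\eta^2$
  respectively.
\end{proposition}

\begin{proof}
  For $X^\ord$, see \cite{Hop,Lau2,Beh}. The supersingular locus is $j = 0$, so the
  previous proof identifies $K^\vee_0X^\tr$ with the completed base change of $V$
  along $\Z[j^{-1}] \to \Z_2((j))$. The $E_2$-term of the descent spectral sequence
  for the action of $\Z_2^\times$ is then obtained from that of $\tmf^\ord$ by the
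  same flat base change. On $\Z_2((j))^\wedge_2$, each differential is a derivation
  with values in an $\F_2$-vector space, and it kills $j^{-1}$. It must vanish,
  since $\F_2((j))$ is generated by $j^{-1}$ and squares. So the entire spectral
  sequence is obtained by base change.
\end{proof}

\section{Background on \texorpdfstring{$K(1)$}{K(1)}-local rings}

If $B$ is a $K(1)$-local $\Einf$ ring, then $\pi_0B$ is naturally a
\textbf{$\theta$-algebra} \cite{Hop}. In particular it has an operation $\theta$
for which $\psi(x) = x^p + p\theta(x)$ is a ring endomorphism. At $p = 2$, the sum
and product formulas read
\begin{equation}\label{theta formulas}
  \theta(x+y) = \theta(x) + \theta(y) - xy, \qquad
  \theta(xy) = \psi(x)\theta(y) + \theta(x)y^2.
\end{equation}
The ring $K^\vee_0B$ is a $\theta$-algebra with a compatible action of
$\Z_p^\times$ by Adams operations. We need to understand $\Einf$ maps out of
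$\tmf^\ord$, and the method depends on the prime.

\subsection{Obstruction theory at odd primes}

\begin{thm}[Goerss--Hopkins {\cite{GH2}}; see {\cite[Section 7]{Beh}}]
  \label{obstructions}
  Let $B'$ and $B$ be $K(1)$-local $\Einf$ rings whose completed $K$-homology is
  even and torsion-free. Let $\alpha: K^\vee_0B' \to K^\vee_0B$ be a
  $\Z_p^\times$-equivariant map of $\theta$-algebras. The obstructions to realizing
  $\alpha$ by an $\Einf$ map, and to the uniqueness of a realization up to
  homotopy, lie respectively in the equivariant Andr\'e--Quillen cohomology groups
  of $\theta$-algebras
  \[ D^{s+1}(K^\vee_0B', K^\vee_sB) \quad\text{and}\quad
     D^{s}(K^\vee_0B', K^\vee_sB), \qquad s \ge 1. \]
\end{thm}

\begin{lemma}\label{odd maps}
  Let $p$ be odd, and let $B$ be as in Theorem \ref{obstructions}. Then
  $\pi_0\Map(\tmf^\ord,B)$ maps bijectively to the set of equivariant
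  $\theta$-algebra maps $V \to K^\vee_0B$.
\end{lemma}

\begin{proof}
  Put $W = K^\vee_sB$. The completed cotangent complex of $V$ is the invertible
  module $\Omega_V$, so we can use the calculation for formally smooth
  $\theta$-algebras in \cite[Section 2.4.3]{GH2}; compare \cite[Section 7]{Beh} and
  \cite[Section 6.4]{VK}. It expresses $D^*(V,W)$ as the continuous hypercohomology
  of $\Z_p^\times$ with coefficients in a complex
  \[ \Hom_V(\Omega_V,W) \longrightarrow \Hom_V(\psi^*\Omega_V,W) \]
  in degrees $0$ and $1$.

  Each term is complete and torsion-free, and its reduction modulo $p$ is a
  discrete semilinear representation over $V/p$. Galois descent along the Igusa
  tower shows that $1+p\Z_p$ has no higher cohomology with such coefficients.
  Neither does $\Z_p^\times$, as $p-1$ is invertible. Thus $D^t(V,W) = 0$ for
  $t \ge 2$. The only remaining obstruction group is $D^1(V,K^\vee_1B)$, and
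  $K^\vee_1B = 0$.
\end{proof}

\subsection{Cells at the prime \texorpdfstring{$2$}{2}}

At $p = 2$, the element $-1$ acts trivially on $V$ and contributes cohomology in
infinitely many degrees. We use a presentation instead.

Let $\zeta \in \pi_{-1}L_{K(1)}S$ be the standard generator, and let $T_\zeta$ be
the initial $K(1)$-local $\Einf$ ring with a nullhomotopy of $\zeta$. The attached
cell carries a class $b \in KO^\vee_0T_\zeta$. If $C$ is a $K(1)$-local $\Einf$ ring
in which $\zeta$ vanishes, then $\Map(T_\zeta,C)$ is a torsor under $\Omega^\infty
C$. Altering a map by $d \in \pi_0C$ alters the image of $b$ by the Hurewicz image
of $d$.

\begin{thm}[Hopkins {\cite{Hop}}, Laures {\cite{Lau2}}]\label{cells}
  There is an element $t \in \pi_0T_\zeta$ with Hurewicz image $\psi(b) - b$, a
  series $h \in \Z_2[x]^\wedge_2$, and an $\Einf$ map $T_\zeta \to \tmf^\ord$, with
  the following properties. The image of $t$ is congruent to $j^{-1}$ modulo $2$,
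  and $\tmf^\ord$ is obtained from $T_\zeta$ by attaching one $K(1)$-local $\Einf$
  cell along $y = \theta(t) - h(t)$.
\end{thm}

In other words, there is a natural fiber sequence
\begin{equation}\label{fiber sequence}
  \Map(\tmf^\ord,C) \longrightarrow \Map(T_\zeta,C)
  \stackrel{y}{\longrightarrow} \Omega^\infty C.
\end{equation}

\section{Uniqueness of the \texorpdfstring{$\Einf$}{E-infinity} structure}

Until section \ref{gluing}, we fix a prime $p$, a choice of $X \in
\{\tmf,\TMF\}$, an $\Einf$ ring $A$, and an equivalence of ring spectra
$X^\wedge_p \simeq A$. The statements of section 2.2 depend only on ring spectra,
so they apply to $A$. Let $i: \tmf \to A$ be the resulting ring map. Our aim is to
replace $i$ by an $\Einf$ map.

\subsection{Height two}

\begin{lemma}\label{etale maps}
  Let $C$ be a $K(2)$-local $\Einf$ algebra over $R$ such that $\pi_0C$ is
  $\m$-adically complete. Then $\Map(\tmf,C)$ is equivalent to the discrete set of
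  ring maps $\tmf \to C$.
\end{lemma}

\begin{proof}
  Write $R^\vee_0\tmf/\m$ as a filtered colimit of finite \'etale algebras. These lift
  uniquely to finite \'etale $R_0$-algebras mapping to $R^\vee_0\tmf$. By
  \cite[Section 7.5]{HA}, they are realized by a diagram of \'etale $R$-algebras
  $Q_\nu$ mapping to $L_{K(2)}(R \wedge \tmf)$. The map from the colimit is an
  isomorphism modulo $\m$, so it is a $K(2)$-equivalence.

  The space of $R$-algebra maps $Q_\nu \to C$ is the discrete set of $R_0$-algebra
  maps $\pi_0Q_\nu \to \pi_0C$. Taking the limit and using completeness, we find
  that $\Map(\tmf,C)$ is the set of $R_0$-algebra maps $R^\vee_0\tmf \to \pi_0C$. On
  the other hand, pro-freeness gives $[\tmf,C] = \Hom_{R_0}(R^\vee_0\tmf,\pi_0C)$,
  and a ring map corresponds to an algebra map.
\end{proof}

\begin{proposition}\label{height two}
  There is an $\Einf$ equivalence $g^\sus: \tmf^\sus \to A^\sus$ which induces the
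  same maps as $i^\sus$ on $R^\vee_*$ and on $K^\vee_*$.
\end{proposition}

\begin{proof}
  Put $C^s = L_{K(2)}(R^{\wedge(s+1)} \wedge A)$. By descent along Morava $E$-theory
  \cite{DH}, $A^\sus$ is the totalization of the cosimplicial $\Einf$ ring
  $C^\bullet$. Each $\pi_*C^s$ is pro-free, so Lemma \ref{etale maps} applies to it.
  Hence $\Map(\tmf,A^\sus)$ is the set of ring maps $\tmf \to C^0$ whose two
  composites to $C^1$ are homotopic. The composite of $i$ with $A \to C^0$ is such a
  map, and it defines $g^\sus$.

  By construction, $g^\sus$ and $i^\sus$ become homotopic in $C^0$. So they agree on
  $R^\vee_*$, and $g^\sus$ is an equivalence. The map $\rho: A^\sus \simeq X^\sus \to
  R$ factors through $C^0$, because its target is a $K(2)$-local $R$-module. Thus
  $\rho g^\sus \simeq \rho i^\sus$. Finally, $K^\vee_*\rho$ is injective by
  Proposition \ref{local facts}(b).
\end{proof}

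\subsection{Height one}

Let $\iota: A^\ord \to A^\tr$ be the canonical $\Einf$ map. Localizing $g^\sus$ gives
an $\Einf$ map
\[ \varphi: \tmf^\ord \longrightarrow \tmf^\tr \longrightarrow A^\tr, \]
and Proposition \ref{height two} shows that $\varphi_* = \iota_*i_*$ on $V$.

\begin{proposition}\label{height one}
  There is an $\Einf$ map $g^\ord$ for which the diagram
  \[ \xymatrix{ & A^\ord \ar[d]^\iota \\
      \tmf^\ord \ar[r]_-\varphi \ar@{-->}[ur]^{g^\ord} & A^\tr } \]
  commutes up to a homotopy of $\Einf$ maps. It induces $i_*$ on $V$.
\end{proposition}

The last sentence is automatic, since $\iota_*$ is injective.

\begin{proof}[Proof for odd $p$]
  Both $\varphi_*$ and the injection $\iota_*$ commute with $\theta$. Hence so does
  $i_*: V \to K^\vee_0A$. Lemma \ref{odd maps} for $B = A^\ord$ realizes $i_*$ by a
  map $g^\ord$, and the same lemma for $B = A^\tr$ supplies the homotopy.
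\end{proof}

\begin{proof}[Proof for $p = 2$]
  Write $B = A^\ord$ and $C = A^\tr$. Their low homotopy groups are given by
  Proposition \ref{homotopy at 2}. The Hurewicz map $\pi_0C \to K^\vee_0C$ is
  injective, since $\pi_0C$ is a discrete valuation ring with uniformizer $2$ and
  the target is nonzero and torsion-free.

  The Hurewicz map $\pi_1C \to KO^\vee_1C$ is also injective. Its source is
  one-dimensional over $\pi_0C/2 = \F_2((j))$, so otherwise $\eta$ would vanish in
  the ring $KO^\vee_*C$. Recall that $C$ is the fiber of $\psi^3 - 1$ on
  $L_{K(1)}(KO \wedge C)$, where $\psi^3$ is the Adams operation. We would then have
  $\eta = \partial z$ for some $z \in KO^\vee_2C$, and so $\eta^2 = \partial(\eta z) =
  0$ in $\pi_2C$. This is false.

  We now lift over the first cell. Since $\zeta$ vanishes in $\tmf^\ord$, it vanishes
  in $B$, and we can choose some $u: T_\zeta \to B$. The restriction of $\varphi$ to
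  $T_\zeta$ differs from $\iota u$ by an element $d \in \pi_0C$. Its image in
  $K^\vee_0C$ is $\varphi_*(b) - \iota_*u_*(b)$. This lies in $K^\vee_0B$ and is
  invariant under $\Z_2^\times$, so $d \in \pi_0B$. After altering $u$ by $d$, we may
  assume that $\varphi|T_\zeta \simeq \iota u$. As $\pi_0B \to \pi_0C$ is injective,
  $u(y) = 0$, and $u$ extends to some $\tilde u: \tmf^\ord \to B$.

  By \eqref{fiber sequence}, the homotopy classes of $\iota\tilde u$ and $\varphi$
  lie in the same orbit of $\pi_1C$. The stabilizer of this orbit is the image of
  \[ y_*: \pi_1(\Map(T_\zeta,C),\iota u) \longrightarrow \pi_1C. \]
  We are still free to alter $\tilde u$ by an element of $\pi_1B$, a group which
  contains $\F_2[j^{-1}]\eta$. It is therefore enough to prove that the image of
  $y_*$ contains $j\F_2[[j]]\eta$.

  The source of $y_*$ is a copy of $\pi_1C$. An element $e$ of it is represented by
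  an $\Einf$ map $\gamma: T_\zeta \to C^{S^1}$, and
  \[ \pi_0(C^{S^1}) = \pi_0C \oplus \pi_1C \]
  is a $\theta$-algebra in which $\pi_1C$ is a $\theta$-stable ideal of square zero.
  This ideal is killed by $2$, so $\psi(e) = 2\theta(e) = 0$. Compared with the
  constant loop, $\gamma$ adds $e$ to the image of $b$. It therefore adds $\psi(e) -
  e = e$ to the image of $\psi(b) - b$. By injectivity of the Hurewicz map on
  $\pi_1$, we conclude that
  \[ \gamma(t) = t_0 + e, \qquad t_0 = \varphi(t) \in \pi_0C. \]
  Here $t_0 \equiv j^{-1}$ modulo $2$, because $\varphi_* = \iota_*i_*$. The sum
  formula in \eqref{theta formulas} now gives
  \[ y_*(e) = \theta(e) + ce, \qquad c = t_0 + h'(t_0) \bmod 2. \]
  Modulo $2$, the derivative $h'$ is a polynomial with only even powers. Hence $c$
  is a nonzero element of $\F_2[j^{-1}]$, and $c^{-1} \in \F_2[[j]]$.

  The Hurewicz image of $\eta$ comes from $\pi_1KO^\wedge_2 = \Z/2$. So $\theta(\eta) =
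  \epsilon\eta$ for some $\epsilon \in \F_2$, and the product formula gives
  \[ y_*(x\eta) = (\epsilon x^2 + cx)\eta, \qquad x \in \F_2((j)). \]
  For any $z \in j\F_2[[j]]$, the map $x \mapsto c^{-1}(z + \epsilon x^2)$ is a
  contraction of $j\F_2[[j]]$. Its fixed point satisfies $y_*(x\eta) = z\eta$.
\end{proof}

\begin{proposition}\label{p-complete}
  There is an $\Einf$ map $g: \tmf \to A$ which induces the same maps as $i$ on
  $K^\vee_*$, on $R^\vee_*$, and on homotopy groups modulo torsion. If $X = \tmf$,
  then $g$ induces an equivalence $\tmf^\wedge_p \simeq A$.
\end{proposition}

\begin{proof}
  Propositions \ref{height two} and \ref{height one} give an $\Einf$ map from $\tmf$
  to $A^\ord \times_{A^\tr} A^\sus$. Its source is connective, so by
  \eqref{fracture} it lifts to $A$. It agrees with $i$ on homotopy modulo torsion
  because it does so on $K^\vee_*$. If $X = \tmf$, it is a $K(1)$-equivalence and a
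  $K(2)$-equivalence, and \eqref{fracture} gives the last claim.
\end{proof}

\subsection{Assembling the primes}\label{gluing}

\begin{thm}\label{uniqueness}
  Let $X$ be $\tmf$, $\Tmf$ or $\TMF$, let $A$ be an $\Einf$ ring, and let $f: X \to
  A$ be an equivalence of ring spectra. There is an $\Einf$ equivalence $X \to A$
  which agrees with $f$ on the even rational homotopy groups.
\end{thm}

\begin{proof}
  First let $X$ be $\tmf$ or $\TMF$, and let $i: \tmf \to A$ be the restriction of
  $f$. For each $p$, Proposition \ref{p-complete} gives $g_p: \tmf \to A^\wedge_p$. The
  rationalization $\tmf_\Q$ is the free rational $\Einf$ ring on $c_4$ and $c_6$, so
  there is also an $\Einf$ map $g_\Q: \tmf \to A_\Q$ which agrees with $i$ on
  homotopy. Consider the square
  \[ \xymatrix{ \tmf \ar[r]^-{(g_p)} \ar[d]_{g_\Q} & \prod_p A^\wedge_p \ar[d] \\
      A_\Q \ar[r] & \bigl(\prod_p A^\wedge_p\bigr)_\Q. } \]
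  On homotopy, each $g_p$ agrees with $i$ up to torsion, and there is no torsion for
  $p \ge 5$. So the two composites agree on $c_4$ and $c_6$. By freeness, the square
  commutes up to a homotopy of $\Einf$ maps. The arithmetic square for $A$ now
  yields an $\Einf$ map $g: \tmf \to A$.

  If $X = \tmf$, then $g$ is an equivalence rationally and after each completion, so
  it is an equivalence.

  If $X = \TMF$, then $g(\Delta^{24})$ differs from the unit $f(\Delta^{24})$ by a
  torsion element, which is nilpotent. So $g$ extends to an $\Einf$ map $\TMF \to A$.
  The extension agrees with $f$ on rational homotopy, and on $K^\vee_*$ and
  $R^\vee_*$ at each prime, since these rings are completed localizations of the
  corresponding rings for $\tmf$. Both spectra are $E(2)$-local after localization
  at any prime, so the extension is an equivalence.

  Finally let $X = \Tmf$. The first case gives an $\Einf$ equivalence $g: \tmf \to
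  \tau_{\ge0}A$. Put $x = g(c_4)$ and $y = g(\Delta^{24})$. Localizing $g$ at $K(1)
  \vee K(2)$ gives $\Tmf^\wedge_p \simeq A^\wedge_p$. By Theorem \ref{global facts}(a),
  the Koszul complex $A/(x,y)$ therefore vanishes after every completion. Its
  homotopy groups are finitely generated, so it is zero, and hence
  \[ A \simeq A[x^{-1}] \times_{A[(xy)^{-1}]} A[y^{-1}]. \]
  The right side is unchanged if $A$ is replaced by its connective cover. So $g$
  identifies it with the pullback that computes $\Tmf$.
\end{proof}

\section{Stable operations and determinants}

In this section we forget all multiplications and study maps of spectra.

\subsection{Realizing operators on modular forms}

Fix a prime $\ell$.

\begin{definition}
  Let $D$ be a weight-preserving linear endomorphism of $M \otimes \Q_\ell$. We call
  $D$ \textbf{realizable} if it is induced by a self-map of $\tmf^\wedge_\ell$. We
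  call $D$ \textbf{$q$-integral} if, on $q$-expansions, it is a finite
  $\Z_\ell$-linear combination of operators
  \[ f \longmapsto \lambda^kP(f), \qquad f \in M_k, \]
  where $\lambda \in \Z_\ell^\times$ and $P$ is a $q$-adically continuous additive
  endomorphism of $\Z[[q]]$, both independent of $k$. The individual terms are not
  required to preserve modular forms.
\end{definition}

\begin{proposition}\label{realization}
  There is a positive integer $m_\ell$, equal to $1$ for $\ell \ge 5$, such that
  $m_\ell D$ is realizable whenever $D$ is $q$-integral.
\end{proposition}

\begin{proof}
  We work $\ell$-locally. Under the duality of Theorem \ref{global facts}(d), the
  unit gives a homomorphism $\tau: \pi_{-21}\Tmf \to \Z_\ell$, and $(\xi,f) \mapsto
  \tau(\xi f)$ is a perfect pairing between $\pi_{-21-2k}\Tmf \otimes \Q_\ell$ and
  $M_k \otimes \Q_\ell$. Since $\tmf$ is connective, the defining property of the
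  Anderson dual gives a surjection
  \[ [\tmf^\wedge_\ell,\tmf^\wedge_\ell] = [\tmf,\Tmf^\wedge_\ell] \longrightarrow
     \Hom(\pi_{-21}(\Tmf \wedge \tmf),\Z_\ell). \]
  If a map induces $D$ on modular forms, its image is the functional
  \[ \tau_D: \xi \otimes f \longmapsto \tau(\xi \cdot Df) \]
  on $\pi_{-21}(\Tmf \wedge \tmf) \otimes \Q = \bigoplus_k \pi_{-21-2k}\Tmf \otimes
  M_k$. The functional $\tau_D$ determines $D$. So an operator $D$ is realizable if
  and only if $\tau_D$ takes values in $\Z_\ell$ on $\pi_{-21}(\Tmf \wedge \tmf)$.

  Put $Y = \tmf[(c_4\Delta^{24})^{-1}]$, and let $\partial: Y \to \Sigma\Tmf$ be the
  boundary map of the pullback in Theorem \ref{global facts}(a). The one-dimensional
  space $\pi_{-21}\Tmf \otimes \Q$ is the weight $-10$ part of
  \[ M[(c_4\Delta)^{-1}]\big/\bigl(M[c_4^{-1}] + M[\Delta^{-1}]\bigr). \]
  In this weight, the functional $\phi \mapsto \CT(\Delta\phi)$ vanishes on
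  $M[c_4^{-1}]$ because $\Delta$ is a cusp form, and on $M[\Delta^{-1}]$ by the
  residue theorem. It takes the value $1$ on $c_6/(c_4\Delta)$. Therefore
  \[ \tau(\partial\phi) = \kappa\CT(\Delta\phi) \]
  for a constant $\kappa \in \Q_\ell$. If $\ell \ge 5$, then $c_6/(c_4\Delta)$ belongs
  to $\pi_{-20}Y$, and so $\kappa \in \Z_\ell$.

  Next, the cokernel of
  \[ \partial: \pi_{-20}(Y \wedge \tmf) \longrightarrow \pi_{-21}(\Tmf \wedge \tmf) \]
  embeds in the sum of the groups $\pi_{-21}(\tmf[x^{-1}] \wedge \tmf)$ for $x = c_4$
  and $x = \Delta^{24}$. Let $F_\ell$ be as in Theorem \ref{global facts}(b), or the
  sphere if $\ell \ge 5$. The spectrum $\tmf[x^{-1}] \wedge F_\ell$ is even and
  Landweber exact, and $MU_*\tmf$ is even. So $\tmf[x^{-1}] \wedge F_\ell \wedge \tmf$
  is even. The bottom cell of $F_\ell$ splits off rationally, so there are maps $S
  \to F_\ell \to S$ whose composite has nonzero degree. This degree, which we take to
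  be $1$ for $\ell \ge 5$, annihilates the cokernel.

  It remains to prove the following. Suppose $\Phi \in \pi_{-20}(Y \wedge \tmf)$ has
  rational image $\sum_\nu \phi_\nu \otimes f_\nu$, with $f_\nu$ of weight $k_\nu$.
  Then
  \begin{equation}\label{integrality}
    \sum_\nu \CT\bigl(\Delta\phi_\nu \cdot \lambda^{k_\nu}P(f_\nu)\bigr) \in \Z_\ell
  \end{equation}
  for all $\lambda$ and $P$. The $q$-expansion map extends to $Y \to
  KU[[q]][q^{-1}]$. Extraction of the coefficient of $q^r$ is realized by a map of
  $KU$-modules to $KU$, by the universal coefficient theorem. We obtain maps of
  spectra $a_r: Y \to KU$ and $a_s: \tmf \to KU$. Apply the composite
  \[ Y \wedge \tmf \xrightarrow{a_r \wedge \psi^\lambda a_s}
     KU \wedge KU^\wedge_\ell \longrightarrow KU^\wedge_\ell \]
  to $\Phi$, where $\psi^\lambda$ is the Adams operation. This shows that
  \[ c_{r,s} = \sum_\nu a_r(\phi_\nu)\lambda^{k_\nu}a_s(f_\nu) \in \Z_\ell. \]
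  The left side of \eqref{integrality} is $\sum_{r,s}c_{r,s}\CT(\Delta q^rP(q^s))$.
  This sum is finite, because the $\phi_\nu$ have poles of bounded order and $P$ is
  continuous. Each of its terms lies in $\Z_\ell$.
\end{proof}

\subsection{Two Hecke algebras}

For a prime $n$, let $U_n$ and $V_n$ be the operators on $\Z[[q]]$ given by
$U_n(\sum a_rq^r) = \sum a_{nr}q^r$ and $V_n(f)(q) = f(q^n)$. The Hecke operator on
$M_k$ is
\[ T_n = U_n + n^{k-1}V_n. \]
Multiplication by $\Delta$ identifies $M_k$ with the space of cusp forms of weight
$k+12$. This gives a second operator on $M_k$, namely
\[ T_n' = \Delta^{-1}T_n\Delta = \Delta^{-1}U_n\Delta + n^{k+11}\Delta^{-1}V_n\Delta. \]
Both $U_n$ and $V_n$ preserve $q\Z[[q]] = \Delta\Z[[q]]$. Hence $T_n$, $T'_n$, and
the scalar operator $n^k$ are all $q$-integral when $n \ne \ell$.

\begin{lemma}\label{irreducible}
  Fix $\ell$ and $N$. The operators $T_n$, $T'_n$ and $n^k$, for primes $n \ne \ell$,
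  generate $\prod_{k \le N}\End(M_k)$ as a $\Q$-algebra.
\end{lemma}

\begin{proof}
  Polynomials in $n^k$ separate the weights. By Burnside's theorem, it suffices to
  show that a nonzero subspace $W \subseteq M_k \otimes \mathbb{C}$ which is stable
  under all the $T_n$ and $T'_n$ is the whole space. We may assume $k \ge 4$.

  By strong multiplicity one, both $W$ and $\Delta W$ are spanned by eigenforms. In
  particular $\Delta W$ contains a cusp form $q + O(q^2)$, so $W$ contains a form
  with nonzero constant term. It follows that $E_k \in W$, and so $\Delta E_k \in
  \Delta W$.

  Let $g$ be any normalized cuspidal eigenform of weight $k+12$. Rankin's formula
  \cite{Ran} for the Petersson product is
  \[ \langle \Delta E_k, g\rangle = \frac{\Gamma(k+11)}{(4\pi)^{k+11}}
     \sum_{r \ge 1}\frac{a_r(\Delta)a_r(g)}{r^{k+11}}. \]
  By Deligne's bound, the terms are $O(r^{-k/2+\varepsilon})$, so the series converges
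  absolutely. Its Euler factor at a prime $n$ is
  \[ (1 - n^{-k})\prod_{\alpha,\beta}(1 - \alpha\beta n^{-k-11})^{-1}, \]
  where $\alpha$ and $\beta$ run over the roots of the Hecke polynomials of $\Delta$
  and $g$. No factor vanishes, so $\langle \Delta E_k,g\rangle \ne 0$. Distinct
  normalized eigenforms are orthogonal, and therefore $g \in \Delta W$. Thus $\Delta
  W$ contains every cusp form of weight $k+12$.
\end{proof}

Let $\Lambda_k \subset M_k$ be the image of $\pi_{2k}\tmf$.

\begin{thm}\label{operations}
  Fix $N$. The image of
  \[ [\tmf^\wedge_\ell,\tmf^\wedge_\ell] \longrightarrow
     \prod_{k \le N}\End(\Lambda_k \otimes \Z_\ell) \]
  has finite index for every prime $\ell$, and the map is onto for all but finitely
  many $\ell$.
\end{thm}

\begin{proof}
  By Proposition \ref{realization} and Lemma \ref{irreducible}, the image spans the
  target over $\Q_\ell$. This is the first claim. For the second, choose finitely
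  many monomials in the operators $T_n$, $T'_n$ and $n^k$ which form a $\Q$-basis of
  $\prod_{k \le N}\End(M_k)$. They involve only finitely many $n$. So for almost all
  $\ell$, they are realizable and form a $\Z_\ell$-basis of the target.
\end{proof}

\subsection{Approximation}

Write $\widehat{\tmf} = \prod_\ell \tmf^\wedge_\ell$. Its rationalization has
homotopy ring $M \otimes \A$.

\begin{thm}\label{approximation}
  Every element $h \in \prod_k SL(M_k \otimes \A)$ can be written as $h =
  \alpha\gamma$, where $\alpha$ is induced by a self-equivalence of the spectrum
  $\widehat{\tmf}$ and $\gamma \in \prod_k SL(M_k)$.
\end{thm}

\begin{proof}
  The ring $[\tmf^\wedge_\ell,\tmf^\wedge_\ell]$ is the limit of the endomorphism
  rings of the Postnikov sections of $\tmf^\wedge_\ell$. These are finite
  $\Z_\ell$-algebras, so the limit is a profinite ring. A continuous surjection of
  profinite rings is onto on units, as one sees from the case of finite rings by
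  compactness. So, by Theorem \ref{operations}, the self-equivalences of
  $\tmf^\wedge_\ell$ have open image in $\prod_{k \le N}GL(\Lambda_k \otimes \Z_\ell)$,
  and this image is the whole group for almost all $\ell$.

  Let $\mathcal{G}_\ell$ be the compact group of automorphisms of $M \otimes \Q_\ell$
  which are induced by self-equivalences of $\tmf^\wedge_\ell$ and have determinant
  $1$ in every weight. It contains all commutators of self-equivalences. Taking
  commutators of diagonal and elementary matrices, we see that its image in
  $\prod_{k \le N}SL(\Lambda_k \otimes \Z_\ell)$ contains all elementary matrices near
  the identity. For almost all $\ell$, it contains all elementary matrices. So this
  image is open, and is everything for almost all $\ell$. Put $\mathcal{G} =
  \prod_\ell\mathcal{G}_\ell$. We have shown that the image $\mathcal{G}_{\le N}$ of
  $\mathcal{G}$ in $\prod_{k \le N}SL(M_k \otimes \A)$ is open.

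  We choose elements $\gamma_k \in SL(M_k)$ one at a time, so that
  \[ (h_k\gamma_k^{-1})_{k \le N} \in \mathcal{G}_{\le N} \]
  for every $N$. Suppose this has been done in weights less than $N$. The elements
  $\gamma_N \in SL(M_N \otimes \A)$ which satisfy the next condition form an open set.
  It is nonempty, since $\mathcal{G}_{\le N} \to \mathcal{G}_{\le N-1}$ is onto. By
  strong approximation for the special linear group, it contains a rational point.
  (If $\dim M_N \le 1$, the group is trivial.) Since $\mathcal{G}$ is compact, the
  resulting element $\alpha = h\gamma^{-1}$ lies in $\mathcal{G}$.
\end{proof}

\section{Exotic multiplications}

\subsection{Regluing the arithmetic square}

Fix a prime $p \equiv 1 \pmod{12}$, for instance $p = 13$. Let $w \in 1 + p\Z_p$,
and view $w$ as a unit of $\A$ whose other components are $1$. Define an
automorphism $h_w$ of the graded $\A$-algebra $M \otimes \A$ by
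\[ h_w(c_4) = w^2c_4, \qquad h_w(c_6) = w^{-3}c_6. \]
Since $\tmf_\Q$ is free on $c_4$ and $c_6$, the restriction of $h_w$ to $M$ is
induced by an $\Einf$ map $\tmf_\Q \to \widehat{\tmf}_\Q$, unique up to homotopy.

\begin{definition}
  The $\Einf$ ring $\tmf^w$ is the pullback
  \[ \xymatrix{ \tmf^w \ar[r] \ar[d] & \widehat{\tmf} \ar[d] \\
      \tmf_\Q \ar[r]_{h_w} & \widehat{\tmf}_\Q. } \]
\end{definition}

For $w = 1$, this is $\tmf$. In general, the top map is an equivalence after
completion at any prime, and the left map is a rational equivalence.

\begin{lemma}\label{homotopy ring}
  The graded rings $\pi_*\tmf^w$ and $\pi_*\tmf$ are isomorphic. The image of
  $\pi_{2k}\tmf^w$ in $M_k$ is $\Lambda_k$.
\end{lemma}

\begin{proof}
  We have $\pi_*\tmf^\wedge_p = \Z_p[c_4,c_6]$, so $h_w$ comes from an automorphism of
  the graded ring $\pi_*\widehat{\tmf}$. The diagram of rings $M \to M \otimes \A
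  \leftarrow \pi_*\widehat{\tmf}$ for $w$ is thus isomorphic to the one for $1$, by an
  isomorphism which is the identity on $M$. The two maps in it are jointly onto, so
  $\pi_*\tmf^w$ is its pullback.
\end{proof}

\begin{proposition}\label{same spectrum}
  The underlying spectrum of $\tmf^w$ is equivalent to $\tmf$.
\end{proposition}

\begin{proof}
  For even $k$, let $r \in \{0,1,2\}$ and $s \in \{0,1\}$ be determined by $4r + 6s
  \equiv k \pmod{12}$. A basis of $M_k$ is given by the monomials
  \[ c_4^{r+3a}c_6^{s+2b}, \qquad a,b \ge 0, \quad 12(a+b) = k - 4r - 6s. \]
  The automorphism $h_w$ multiplies such a monomial by $w^{2r-3s}w^{6(a-b)}$, and the
  sum of $a-b$ over the basis is zero. Let $\sigma$ act in weight $k$ by the scalar
  $w^{2r-3s}$. Then $\sigma^{-1}h_w$ has determinant $1$ in every weight.

  This scalar depends only on $k$ modulo $12$. Since $p \equiv 1 \pmod{12}$, every
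  function $\Z/12 \to \Z_p$ is a $\Z_p$-linear combination of the characters $k
  \mapsto \lambda^k$ with $\lambda^{12} = 1$. So $\sigma$ is $q$-integral at $p$, and
  Proposition \ref{realization} realizes it by a self-map of $\tmf^\wedge_p$. This map
  is an isomorphism on homotopy groups. At the other primes $\sigma$ is the identity.

  Applying Theorem \ref{approximation} to $\sigma^{-1}h_w$, we get $h_w =
  \beta\gamma$, where $\beta$ is induced by a self-equivalence of $\widehat{\tmf}$ and
  $\gamma$ is a graded linear automorphism of $M$. Maps between rational spectra
  correspond bijectively to maps between their homotopy groups. We therefore have a
  homotopy commutative diagram of spectra
  \[ \xymatrix{ \tmf_\Q \ar[r]^{h_w} \ar[d]_\gamma &
      \widehat{\tmf}_\Q \ar[d]^{\beta^{-1}} &
      \widehat{\tmf} \ar[l] \ar[d]^{\beta^{-1}} \\
      \tmf_\Q \ar[r]_{h_1} & \widehat{\tmf}_\Q & \widehat{\tmf} \ar[l] } \]
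  whose vertical maps are equivalences. Taking pullbacks of the rows gives $\tmf^w
  \simeq \tmf$.
\end{proof}

\subsection{Distinguishing the multiplications}

We have just seen that additive self-equivalences of $\tmf^\wedge_p$ are plentiful.
Multiplicative ones are scarce, because they must respect the lift of Frobenius.

\begin{lemma}\label{rigidity}
  Suppose that an automorphism of the ring spectrum $\tmf^\wedge_p$ multiplies $c_4$
  by $u$ and $c_6$ by $v$, where $u,v \in 1 + p\Z_p$. Then $u^3 = v^2$.
\end{lemma}

\begin{proof}
  By Proposition \ref{p-complete}, there is an $\Einf$ automorphism $g$ with the same
  effect on homotopy groups. It acts on the $\theta$-algebra $O = \pi_0\tmf^\ord$,
  which is the completion of the weight zero part of $\Z_p[c_4,c_6,E_{p-1}^{-1}]$.
  This ring is torsion-free, $O/p$ is reduced, and $g$ is the identity on $O/p$.

  Suppose that $g = 1 + p^m\delta$ on $O$, with $m \ge 1$. Modulo $p$, the map
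  $\delta$ is a derivation, so it kills $\psi(x) = x^p + p\theta(x)$. Since $g$
  commutes with $\psi$, we obtain
  \[ \delta(x)^p \equiv \psi(\delta(x)) = \delta(\psi(x)) \equiv 0 \pmod p. \]
  Thus $\delta$ is divisible by $p$. By induction, $g$ is the identity on $O$.

  In particular, $g$ fixes $c_4^{3(p-1)}/E_{p-1}^{12}$ and
  $c_6^{2(p-1)}/E_{p-1}^{12}$. Comparing the two gives $(u^3/v^2)^{p-1} = 1$, and the
  group $1 + p\Z_p$ is torsion-free.
\end{proof}

\begin{thm}\label{exotic}
  For $w \in 1 + p\Z_p$, the $\Einf$ ring $\tmf^w$ has the same underlying spectrum as
  $\tmf$, an isomorphic homotopy ring, and $\Einf$ equivalent rationalization and
  completions. If $\tmf^w$ and $\tmf^{w'}$ are equivalent as ring spectra, then $w =
  w'$.
\end{thm}

\begin{proof}
  In view of Lemma \ref{homotopy ring} and Proposition \ref{same spectrum}, only the
  last claim remains. Let $f: \tmf^w \to \tmf^{w'}$ be an equivalence of ring spectra.
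  Its rationalization preserves the rank one lattices $\Lambda_4$ and $\Lambda_6$, so
  it multiplies each of $c_4$ and $c_6$ by a sign. Put $z = w'/w$. Comparing the two
  defining squares, we see that the $p$-completion of $f$ is an automorphism of the
  ring spectrum $\tmf^\wedge_p$ with
  \[ c_4 \longmapsto \pm z^2c_4, \qquad c_6 \longmapsto \pm z^{-3}c_6. \]
  Lemma \ref{rigidity} applies to the square of this automorphism, with $u = z^4$ and
  $v = z^{-6}$. It gives $z^{24} = 1$, and hence $z = 1$.
\end{proof}

\begin{remark}
  The equivalence in Proposition \ref{same spectrum} is the identity on $\pi_0 = \Z$.
  Transporting the structures along it therefore gives $2^{\aleph_0}$ inequivalent
  $\Einf$ structures on the spectrum $\tmf$, all with the usual unit. We do not claim
  that these exhaust its $\Einf$ structures.
\end{remark}

\begin{thebibliography}{Dav2}

\bibitem[AC]{AC} J.~F. Adams and F.~W. Clarke, \emph{Stable operations on complex
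  $K$-theory}, Illinois J. Math. \textbf{21} (1977).

\bibitem[Bak]{Bak} A.~Baker, \emph{Hecke operators as operations in elliptic
  cohomology}, J. Pure Appl. Algebra \textbf{63} (1990).

\bibitem[BR1]{BR1} A.~Baker and B.~Richter, \emph{On the $\Gamma$-cohomology of
  rings of numerical polynomials and $E_\infty$ structures on $K$-theory},
  Comment. Math. Helv. \textbf{80} (2005).

\bibitem[BR2]{BR2} A.~Baker and B.~Richter, \emph{Uniqueness of $E_\infty$
  structures for connective covers}, Proc. Amer. Math. Soc. \textbf{136} (2008).

\bibitem[Beh]{Beh} M.~Behrens, \emph{The construction of tmf}, in Topological
  modular forms, Math. Surveys Monogr. 201, Amer. Math. Soc., 2014.

\bibitem[BRo]{BRo} R.~R. Bruner and J.~Rognes, \emph{The Adams spectral sequence
  for topological modular forms}, Math. Surveys Monogr. 253, Amer. Math. Soc., 2021.

\bibitem[Dav1]{Dav1} J.~M. Davies, \emph{Elliptic cohomology is unique up to
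  homotopy}, J. Aust. Math. Soc. \textbf{115} (2023).

\bibitem[Dav2]{Dav2} J.~M. Davies, \emph{Hecke operators on topological modular
  forms}, Adv. Math. \textbf{452} (2024).

\bibitem[DH]{DH} E.~S. Devinatz and M.~J. Hopkins, \emph{Homotopy fixed point
  spectra for closed subgroups of the Morava stabilizer groups}, Topology
  \textbf{43} (2004).

\bibitem[DHS]{DHS} E.~S. Devinatz, M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence
  and stable homotopy theory I}, Ann. of Math. \textbf{128} (1988).

\bibitem[GH1]{GH1} P.~G. Goerss and M.~J. Hopkins, \emph{Moduli spaces of
  commutative ring spectra}, in Structured ring spectra, London Math. Soc. Lecture
  Note Ser. 315, Cambridge Univ. Press, 2004.

\bibitem[GH2]{GH2} P.~G. Goerss and M.~J. Hopkins, \emph{Moduli problems for
  structured ring spectra}, manuscript, 2005.

\bibitem[HY]{HY} J.~Hahn and A.~Yuan, \emph{Exotic multiplications on periodic
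  complex bordism}, J. Topol. \textbf{13} (2020).

\bibitem[HL]{HL} M.~Hill and T.~Lawson, \emph{Topological modular forms with level
  structure}, Invent. Math. \textbf{203} (2016).

\bibitem[Hop]{Hop} M.~J. Hopkins, \emph{$K(1)$-local $E_\infty$-ring spectra}, in
  Topological modular forms, Math. Surveys Monogr. 201, Amer. Math. Soc., 2014.

\bibitem[Lau1]{Lau1} G.~Laures, \emph{The topological $q$-expansion principle},
  Topology \textbf{38} (1999).

\bibitem[Lau2]{Lau2} G.~Laures, \emph{$K(1)$-local topological modular forms},
  Invent. Math. \textbf{157} (2004).

\bibitem[Lur]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mat]{Mat} A.~Mathew, \emph{The homology of tmf}, Homology Homotopy Appl.
  \textbf{18} (2016).

\bibitem[MM]{MM} A.~Mathew and L.~Meier, \emph{Affineness and chromatic homotopy
  theory}, J. Topol. \textbf{8} (2015).

\bibitem[Ran]{Ran} R.~A. Rankin, \emph{The scalar product of modular forms}, Proc.
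  London Math. Soc. (3) \textbf{2} (1952).

\bibitem[Rec]{Rec} D.~L. Rector, \emph{Loop structures on the homotopy type of
  $S^3$}, in Symposium on Algebraic Topology, Lecture Notes in Math. 249, Springer,
  1971.

\bibitem[Sto]{Sto} V.~Stojanoska, \emph{Duality for topological modular forms},
  Doc. Math. \textbf{17} (2012).

\bibitem[VK]{VK} P.~VanKoughnett, \emph{Localizations of Morava $E$-theory and
  deformations of formal groups}, arXiv preprint, 2021.

\bibitem[Wil]{Wil} C.~W. Wilkerson, \emph{Applications of minimal simplicial
  groups}, Topology \textbf{15} (1976).

\bibitem[Zab]{Zab} A.~Zabrodsky, \emph{$p$ equivalences and homotopy type}, in
  Localization in group theory and homotopy theory, Lecture Notes in Math. 418,
  Springer, 1974.

\end{thebibliography}

\end{document}
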